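\documentclass[a4paper,11pt,oneside]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Bord}{\mathbf{Bord}}
\newcommand{\TBord}{\mathbf{TBord}}
\newcommand{\Cat}{\mathbf{Cat}}
\newcommand{\Kar}{\mathbf{Kar}}
\newcommand{\Map}{\mathbf{Map}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ar}{\mathrm{Ar}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathscr{V}}
\newcommand{\Psh}{\mathscr{P}}
\newcommand{\cond}{\rightsquigarrow}

\begin{document}
\title{The Cobordism Hypothesis for Topological Manifolds}
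\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the cobordism hypothesis for topological manifolds, which Lurie left open in dimensions $n \geq 4$. Our main result is that for $n \neq 4$, the functor from the smooth framed bordism $(\infty,n)$-category to the topological one becomes an equivalence after Karoubi completion. Combined with the smooth cobordism hypothesis, this shows that field theories on framed topological manifolds with a Karoubi complete target are classified by fully dualizable objects. The action of $O(n)$ on these objects therefore extends to the homeomorphism group $\Top(n)$, and we show that homotopy fixed points of the extended action classify field theories on smoothable topological manifolds. Freedman's contractible $4$-manifolds show that neither the completeness assumption nor the exclusion of $n = 4$ can be dropped.
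\end{abstract}

\section{Introduction}

Despite its name, a topological quantum field theory is an invariant of smooth manifolds, and the tools by which such theories are classified belong to smooth topology. This is true of the bicategorical classification of Schommer-Pries \cite{SPthesis}, which rests on Cerf theory. It is equally true of the \emph{cobordism hypothesis} of Baez and Dolan \cite{BD}, in the form given by Lurie \cite{Lurie} for $n$-fold Segal spaces. The latter states that a symmetric monoidal functor out of the $(\infty,n)$-category $\Bord_n^{fr}$ of smooth framed bordisms is the same thing as a fully dualizable object of its target. One consequence is that $O(n)$ acts on the space of such objects.

Much effort has gone into carrying this statement to other settings. The homotopy bicategories of Rom\"o \cite{Romo}, for instance, were built in part to bring it to bear on field theories defined by means of bicategories. Here we keep the model of higher category fixed and vary the manifolds. Lurie observes that nothing changes for framed piecewise linear manifolds, and records that no analogue is known for topological manifolds once $n \geq 4$ \cite[Remark 2.4.30]{Lurie}. The difficulty is easy to locate. The cobordism hypothesis encodes the calculus of handles, a topological $4$-manifold has a handle decomposition only if it is smoothable, and $4$-manifolds occur as morphisms in every bordism category of dimension at least four.

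Our starting point is that a non-smoothable $4$-manifold may still be a \emph{retract} of a smooth one. Suppose $Y$ is a closed topological $4$-manifold such that $Y \times \R$ is framed. Then $Y \times \R$ can be smoothed, and a regular level set of a smooth approximation to the projection is a smooth $4$-manifold $X \subset Y \times (0,1)$. It cuts $Y \times [0,1]$ into bordisms
$$
Y \xrightarrow{\ i\ } X \xrightarrow{\ r\ } Y, \qquad r \circ i = 1_Y.
$$
The other composite $i \circ r$ is a framed $5$-manifold with smooth boundary, so it is smoothable. A smooth $5$-dimensional theory thus provides an idempotent, whose image should be its value on $Y$.

In higher codimension the same construction produces a \emph{condensate}, the higher retract of Gaiotto and Johnson-Freyd \cite{GJF}. A higher category containing all of its condensates is called \emph{Karoubi complete}. Any target may be completed without changing its spaces of top-dimensional morphisms, and the higher categories of vector spaces in \cite{GJF} are defined by just such completions.

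Let $\theta$ be a vector bundle of rank $n$, prescribing a tangential structure, and consider the functor
$$
f : \Bord_n^\theta \rightarrow \TBord_n^\theta
$$
from smooth to topological bordisms. We prove the following.
\begin{enumerate}
\item For $n \neq 4$, the functor $f$ induces an equivalence of Karoubi completions (Theorem \ref{thm:main}). Every smooth theory with a Karoubi complete target therefore extends to topological $\theta$-bordisms, uniquely up to a contractible choice. This does not use the cobordism hypothesis.
\item Granting the smooth cobordism hypothesis, for $n \neq 4$ and a Karoubi complete target, field theories on framed topological manifolds are classified by fully dualizable objects. The action of $O(n)$ on these objects extends to $\Top(n)$ (Theorem \ref{thm:topCH}).
\item Under the same assumptions, for any topological tangential structure, homotopy fixed points of this action classify field theories on smoothable topological manifolds (Theorem \ref{thm:fixed}). In particular, a smooth theory is a homeomorphism invariant whenever its fixed point structure extends to $\Top(n)$.
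\item For framings, $f$ itself is an equivalence exactly when $n \leq 3$. For $n = 4$ it is not an equivalence even after completion (Theorem \ref{thm:sharp}).
\end{enumerate}
The framed question is thereby settled in every dimension. For other tangential structures one step remains, which we do not take: we do not prove that a theory on smoothable manifolds extends to those $n$-manifolds whose tangent microbundle underlies no vector bundle. Nor do we determine whether $\Top(n)$ is the whole automorphism group of the completed bordism category.

\subsection{Previous Results}

The closest earlier work is that of Gomez-Lopez and Kupers \cite{GLK}, who determine the classifying space of the unextended topological cobordism category in dimensions other than four. This is the case of invertible theories. They compare with the smooth category by smoothing theory and then vary the tangential structure, and we follow the same outline. Passing to a classifying space inverts every bordism, so the distinction between a retract and an equivalence plays no part there. Likewise, on invertible objects the action of $O(n)$ is given by the $J$-homomorphism \cite{Lurie,DS}, for which an extension to $\Top(n)$ is evident.

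For arbitrary targets, Lurie's remark gives an action of $PL(n)$, and it is conjectured in \cite{dagger} that $PL(n)$ is the automorphism group of the theory of $(\infty,n)$-categories with adjoints. Our results do not conflict with this, since the action of $\Top(n)$ is obtained only after completion. In dimension four, Reutter \cite{Reutter} shows that semisimple oriented theories agree on homeomorphic smooth manifolds, and non-smoothable $4$-manifolds appear in Novey's recent study of unextended theories \cite{Novey}.

Condensates and Karoubi completion are due to Gaiotto and Johnson-Freyd \cite{GJF}, building on the two-dimensional constructions of Carqueville and Runkel \cite{CR} and of Douglas and Reutter \cite{DR}. We need the universal property of the completion for $(\infty,n)$-categories and include a proof, which makes no use of condensation monads. That manifolds over $\R^m$ give rise to idempotents is an old theme of geometric topology, found in Siebenmann's end obstruction \cite{Sieb} and in the bounded $K$-theory of Pedersen and Weibel \cite{PW}. Our geometric inputs are the smoothing theory of Kirby and Siebenmann \cite{KS} and topological transversality, as completed by Quinn \cite{Quinn}.

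\tableofcontents

\section{Condensates and Karoubi Completion}

We first set up the category theory. Write $\Cat_n$ for the $\infty$-category of small $(\infty,n)$-categories, modeled by complete $n$-fold Segal spaces, so that $\Cat_0$ is the $\infty$-category of spaces. We use freely that an $(\infty,n)$-category $C$ is a category enriched in $\Cat_{n-1}$ \cite{GH,Haugseng}, and write $C(x,y)$ for its hom-categories. Since $\Cat_n$ is Cartesian closed, it is itself a large $(\infty,n+1)$-category.

\subsection{Condensates}

The definition of a retract asks for an equation $r \circ i = 1$. A condensate is obtained by replacing this equation with a retraction one dimension higher, and so on until no dimensions remain.

\begin{definition}[{\cite{GJF}}] \label{def:cond}
Let $x$ and $y$ be objects of an $(\infty,n)$-category $C$. We say that $y$ is a \emph{condensate} of $x$, written $x \cond y$, in the following cases.
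\begin{enumerate}
\item If $n = 0$, when $x$ and $y$ lie in the same path component.
\item If $n > 0$, when there are morphisms $r : x \rightarrow y$ and $i : y \rightarrow x$ such that $r \circ i \cond 1_y$ in the $(\infty,n-1)$-category $C(y,y)$.
\end{enumerate}
\end{definition}

For $n = 1$, a condensate is just a retract.

\begin{lemma} \label{lem:basic}
The relation $\cond$ is preserved by functors, holds between equivalent objects and is transitive. It is unchanged by reversing the $1$-morphisms of $C$, and in a product of categories it is the product relation.
\end{lemma}

\begin{proof}
Each claim follows by induction on $n$, and only transitivity needs comment. Suppose $(r,i)$ exhibits $x \cond y$ and $(r',i')$ exhibits $y \cond z$. Applying the functor $g \mapsto r' g i'$ to $ri \cond 1_y$ gives $r'rii' \cond r'i'$. Since $r'i' \cond 1_z$, the inductive hypothesis shows that $(r'r, ii')$ exhibits $x \cond z$.
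\end{proof}

\begin{definition} \label{def:kareq}
A map of spaces is a \emph{Karoubi equivalence} if it is an equivalence. For $n > 0$, a functor $u : C \rightarrow D$ of $(\infty,n)$-categories is a \emph{Karoubi equivalence} if every $C(x,y) \rightarrow D(ux,uy)$ is one and every object of $D$ is a condensate of an object $ux$.
\end{definition}

Unwinding the induction, we are asking for two things. Given parallel $(n-1)$-morphisms of $C$, the functor $u$ must induce an equivalence on the space of $n$-morphisms between them. Given $k < n$ and parallel $(k-1)$-morphisms $a, b$ of $C$, every $k$-morphism $ua \rightarrow ub$ must be a condensate of the image of a $k$-morphism $a \rightarrow b$. Here and below, $a$ and $b$ are absent when $k = 0$. By Lemma \ref{lem:basic}, a product of Karoubi equivalences is a Karoubi equivalence.

A retract of an equivalence is an equivalence. The following is the appropriate generalization. We write $\Ar(\Cat_d)$ for the $(\infty,d+1)$-category of functors $[1] \rightarrow \Cat_d$.

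\begin{lemma} \label{lem:condeq}
Suppose $v \cond u$ in $\Ar(\Cat_d)$. If $v$ is a Karoubi equivalence, then so is $u$.
\end{lemma}

\begin{proof}
The case $d = 0$ is the statement just recalled. Let $d > 0$ and write $u : A \rightarrow B$. We are given $r : v \rightarrow u$ and $i : u \rightarrow v$ with $ri \cond 1_u$. This in turn provides $\rho : ri \rightarrow 1_u$ and $\iota : 1_u \rightarrow ri$ such that the identity of $1_u$ is a condensate of $\rho\iota$.

Let $b$ be an object of $B$. Evaluating at $b$ gives $r(ib) \cond b$. By assumption $v(x) \cond ib$ for some $x$, so
$$
u(rx) \simeq r(vx) \cond r(ib) \cond b.
$$
This is the condition on objects.

Now let $a, a'$ be objects of $A$, and write $u_{a,a'} \in \Ar(\Cat_{d-1})$ for the functor $A(a,a') \rightarrow B(ua,ua')$. Define morphisms in $\Ar(\Cat_{d-1})$ by
$$
I : u_{a,a'} \rightarrow v_{ia,ia'}, \quad g \mapsto i(g), \qquad\qquad
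R : v_{ia,ia'} \rightarrow u_{a,a'}, \quad h \mapsto \rho_{a'} \circ r(h) \circ \iota_a.
$$
By naturality of $\iota$, the composite $RI$ is $g \mapsto \rho_{a'} \circ \iota_{a'} \circ g$. It is thus the image of $\rho\iota$ under the functor
$$
\End(1_u) \rightarrow A(a',a') \rightarrow \End(u_{a,a'})
$$
given by evaluation at $a'$ followed by postcomposition. This functor sends the identity to the identity, so $RI \cond 1$. Hence $v_{ia,ia'} \cond u_{a,a'}$, and $u_{a,a'}$ is a Karoubi equivalence by induction.
\end{proof}

\subsection{Karoubi Complete $(\infty,n)$-Categories}

\begin{definition} \label{def:complete}
Every space is \emph{Karoubi complete}. For $n > 0$, an $(\infty,n)$-category $E$ is \emph{Karoubi complete} if its hom-categories are, and if $E$ is closed under condensates in every $(\infty,n)$-category with Karoubi complete hom-categories which contains it as a full subcategory. Write $\Kar_n \subseteq \Cat_n$ for the full subcategory of these.
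\end{definition}

For $n = 1$ this is idempotent completeness. We will construct the completion inside a category of enriched presheaves. Let $\V$ be a presentable Cartesian closed $\infty$-category, and write $\Psh(C)$ for the $\V$-category of $\V$-valued presheaves on a small $\V$-category $C$. We require the following facts \cite{Hinich1,Hinich2,Heine}.
\begin{enumerate}
\item[(P1)] The Yoneda embedding $C \rightarrow \Psh(C)$ is fully faithful. For any presentable $\V$-module $M$, restriction along it identifies colimit-preserving $\V$-linear functors $\Psh(C) \rightarrow M$ with $\V$-functors $C \rightarrow M$.
\item[(P2)] A fully faithful $j : A \rightarrow B$ induces a fully faithful $j_! : \Psh(A) \rightarrow \Psh(B)$, left adjoint to restriction $j^*$.
\item[(P3)] Let $\kappa$ be an uncountable regular cardinal such that $\V$ is $\kappa$-compactly generated and its $\kappa$-compact objects are closed under finite products. Then the functor sending $C$ to the $\V$-category $\Psh(C)^\kappa$ of $\kappa$-compact presheaves preserves $\kappa$-filtered colimits.
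\end{enumerate}
The third follows from the first: on $\kappa$-compactly generated $\V$-modules, $\Psh$ is left adjoint to the passage to $\kappa$-compact objects, and the latter preserves $\kappa$-filtered colimits.

\begin{theorem} \label{thm:completion}
Let $n \geq 0$.
\begin{enumerate}
\item Every $C \in \Cat_n$ admits a Karoubi equivalence $C \rightarrow \widehat{C}$ with $\widehat{C}$ Karoubi complete.
\item If $u : C \rightarrow D$ is a Karoubi equivalence and $E$ is Karoubi complete, then $\Map(D,E) \rightarrow \Map(C,E)$ is an equivalence.
\item The resulting localization $\Cat_n \rightarrow \Kar_n$ is accessible and preserves finite products.
\end{enumerate}
\end{theorem}

\begin{proof}
There is nothing to prove for $n = 0$. Suppose the theorem holds for $n-1$. Then $\V := \Kar_{n-1}$ is presentable and is an exponential ideal in $\Cat_{n-1}$. We may identify $\V$-categories with $(\infty,n)$-categories whose hom-categories are Karoubi complete. They form a reflective subcategory of $\Cat_n$, whose reflection $C \rightarrow C'$ is essentially surjective and completes each hom-category \cite{GH}. Note also that a Karoubi equivalence between objects of $\V$ is an equivalence, by (2) for $n-1$. Together with Lemma \ref{lem:condeq}, this gives the principle behind the whole proof:
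\begin{quote}
$(\ast)$ A transformation between $\V$-valued $\V$-functors which is invertible at an object $x$ is invertible at every condensate of $x$.
\end{quote}
Indeed, such a transformation is a functor into $\Ar(\Cat_{n-1})$, and functors preserve condensates.

Call a fully faithful $\V$-functor $j : A \rightarrow B$ \emph{dense} if every object of $B$ is a condensate of an object of $A$. In this case $j^*$ is conservative by $(\ast)$. By (P2), $j_!$ and $j^*$ are then inverse equivalences.

To prove (1), let $\widehat{C} \subseteq \Psh(C')$ be the full subcategory on the condensates of representable presheaves. Choose $\kappa$ as in (P3), large enough that $\V \subseteq \Cat_{n-1}$ preserves $\kappa$-filtered colimits. For a $\kappa$-filtered diagram of presheaves $F_\lambda$, the map
$$
\mathrm{colim}_\lambda\, \mathrm{Hom}(y, F_\lambda) \rightarrow \mathrm{Hom}(y, \mathrm{colim}_\lambda\, F_\lambda)
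$$
is invertible for representable $y$, so by $(\ast)$ it is invertible for all $y \in \widehat{C}$. Thus $\widehat{C} \subseteq \Psh(C')^\kappa$, and in particular $\widehat{C}$ is small. The functor $C \rightarrow \widehat{C}$ is a Karoubi equivalence by construction.

We check that $\widehat{C}$ is Karoubi complete. Suppose it is a full subcategory of a $\V$-category containing a condensate $y$ of one of its objects, and let $B$ be the full subcategory on $\widehat{C}$ and $y$. By transitivity, $C' \rightarrow B$ is dense. Hence $B \rightarrow \Psh(B) \simeq \Psh(C')$ is fully faithful, and it extends the inclusion of $\widehat{C}$. It sends $y$ to a condensate of a representable, so $y$ lies in $\widehat{C}$.

For (2), we have $\Map(C,E) \simeq \Map(C',E)$ and likewise for $D$. By the inductive hypothesis $u' : C' \rightarrow D'$ is fully faithful, and it is dense. So $\Psh(C') \simeq \Psh(D')$, and (P1) gives
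$$
\Map(D', \Psh(E)) \simeq \Map(C', \Psh(E)).
$$
Since $E$ is closed under condensates in $\Psh(E)$, a functor $D' \rightarrow \Psh(E)$ lands in $E$ if and only if its restriction to $C'$ does. This proves (2).

By (1) and (2), $C \mapsto \widehat{C}$ is left adjoint to the inclusion of $\Kar_n$. It preserves finite products, because both Karoubi equivalences and local objects are closed under them. Finally, the functors $C \mapsto C'$ and $C' \mapsto \Psh(C')^\kappa$ preserve $\kappa$-filtered colimits. A relation $x \cond y$ is witnessed by finitely many cells and one path, so if it holds in a filtered colimit then it holds at some stage. Thus $C \mapsto \widehat{C}$ preserves $\kappa$-filtered colimits as an endofunctor of $\Cat_n$, which proves (3).
\end{proof}

A symmetric monoidal $(\infty,n)$-category is a commutative monoid in $\Cat_n$. Since completion preserves products, it carries these to symmetric monoidal categories. Applying part (2) to each level of a commutative monoid, we obtain the form of the theorem we will use.

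\begin{corollary} \label{cor:monoidal}
Let $u : C \rightarrow D$ be a symmetric monoidal functor which is a Karoubi equivalence, and let $E$ be symmetric monoidal and Karoubi complete. Then $\Map^\otimes(D,E) \rightarrow \Map^\otimes(C,E)$ is an equivalence.
\end{corollary}

\section{Bordisms of Varying Smoothness}

We now turn to the two bordism categories being compared. We give a single definition covering both, and then state the two theorems of geometric topology on which the comparison rests.

\subsection{Tangential Structures}

Let $\Top(n)$ be the simplicial group of germs at $0$ of origin-preserving homeomorphisms of $\R^n$. It is equivalent to the group of all homeomorphisms of $\R^n$, and $B\Top(n)$ classifies microbundles of rank $n$ \cite{KS}.

\begin{definition}
A \emph{tangential structure} is a rank $n$ microbundle $\theta$ over a space $S$. A \emph{topological $\theta$-structure} on a topological $n$-manifold $M$ is a microbundle map $\tau M \rightarrow \theta$ from its tangent microbundle. If $\theta$ is a vector bundle and $M$ is smooth, a \emph{smooth $\theta$-structure} is a vector bundle map $TM \rightarrow \theta$.
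\end{definition}

Up to homotopy, these are lifts to $S$ of the classifying map $M \rightarrow B\Top(n)$ or $M \rightarrow BO(n)$, respectively. When $S$ is a point we speak of \emph{framings} and write $\theta = fr$. The exponential map of a Riemannian metric turns a smooth $\theta$-structure into a topological one. Our smooth manifolds will be embedded in Euclidean space, and we use the induced metric.

\subsection{Bordism Categories}

We follow the construction of \cite{Lurie,CS}, requiring bordisms to be cylindrical near their cuts as in \cite{SPinv}. Below, `manifold' and `submersion' may be read throughout in either the smooth or the topological sense.

\begin{definition}
A \emph{$\theta$-bordism} of shape $(k_1, \cdots, k_n)$ consists of the following data:
\begin{enumerate}
\item real numbers $t^i_0 \leq \cdots \leq t^i_{k_i}$ for $1 \leq i \leq n$, called the \emph{cuts};
\item the germ, along the box $\prod_i [t^i_0, t^i_{k_i}]$, of an $n$-manifold $M \subset \R^n \times \R^\infty$ which is proper over $\R^n$;
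\item a $\theta$-structure on $M$.
\end{enumerate}
Near each hyperplane $x_i = t^i_j$, we require $M$ and its $\theta$-structure to be locally invariant under translation in the coordinates $x_i, \cdots, x_n$.
\end{definition}

Bordisms of a given shape form a simplicial set. Its $q$-simplices are families over $\Delta^q$ whose total space lies in some $\Delta^q \times \R^n \times \R^N$ and maps to $\Delta^q$ by a submersion. Deleting and repeating cuts makes these into an $n$-uple simplicial space. Labeling the components of $M$ by the elements of a finite set then gives a diagram on $\mathbf{Fin}_* \times (\Delta^{op})^n$.

\begin{notation}
Write $\Bord_n^\theta$ for this diagram in the smooth case and $\TBord_n^\theta$ in the topological case. If $\theta$ is a vector bundle, write $f : \Bord_n^\theta \rightarrow \TBord_n^\theta$ for the forgetful map.
\end{notation}

It is convenient to extend bordisms cylindrically to infinity, so that corners never appear. A $k$-morphism is then a $k$-manifold $Y$ without boundary, with a translation-invariant $\theta$-structure on $Y \times \R^{n-k}$. Outside a compact set it is a union of cylinders on its various sources and targets. We call data on $Y$ \emph{standard at infinity} if they agree with this description outside a compact set.

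\begin{proposition} \label{prop:bord}
$\Bord_n^\theta$ and $\TBord_n^\theta$ are symmetric monoidal $n$-fold Segal spaces. In each, the space of $k$-morphisms $a \rightarrow b$ is the moduli space of $k$-manifolds $Y$ with a translation-invariant $\theta$-structure on $Y \times \R^{n-k}$, standard at infinity. Composition is given by gluing, and the identity of $Y$ is $Y \times \R$.
\end{proposition}

\begin{proof}
This is the usual description in the smooth case \cite{CS,SPinv}, and the usual argument applies in both. A proper submersion with manifold fibers is a fiber bundle, and over a simplex a trivialization given near a closed subset may be extended. For the topological version, see \cite[Essay II, \S 1]{KS}. Apply this to the faces of the grid of cuts in order of increasing dimension. It follows that every family over $\Delta^q$ is trivial, compatibly with the product structures near the cuts.

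The positions of the cuts, the map to $\R^n$ away from the cuts and the embedding in $\R^\infty$ are contractible choices. So the space of bordisms of a given shape is the moduli space of abstract $\theta$-manifolds divided into collared pieces. Such an object is the same as its pieces together with identifications of their common faces, which is the Segal condition. If $k_i = 0$, then $M$ is a product in the directions $i, \cdots, n$, so the later cuts carry no information. This is essential constancy. Finally, a labeled manifold is the disjoint union of its labeled parts.
\end{proof}

These Segal spaces need not be complete, and we use the same names for the $(\infty,n)$-categories they present. Passing to the associated complete Segal space is surjective on equivalence classes of objects and commutes with taking hom-categories \cite{GH,Haugseng}. The conditions of Definition \ref{def:kareq} may therefore be checked on bordisms themselves.

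\subsection{Smoothing and Transversality}

\begin{theorem}[{\cite[Essay V, \S 2]{KS}}] \label{thm:smoothing}
Let $W$ be a topological $n$-manifold without boundary, where $n \neq 4$, with a smooth structure given near a closed subset $C$. Then the space of smooth structures on $W$ relative to $C$ is equivalent to the space of lifts of $W \rightarrow B\Top(n)$ to $BO(n)$ relative to $C$.
\end{theorem}

Now let $\theta$ be a vector bundle over $S$. A lift to $BO(n)$ together with a further lift to $S$ is the same as a lift to $S$. This gives the following.

\begin{corollary} \label{cor:smoothing}
In this situation, suppose a smooth $\theta$-structure is also given near $C$. Then, relative to $C$, the forgetful map
$$
\{\text{smooth structures on $W$ with a smooth $\theta$-structure}\} \rightarrow \{\text{topological $\theta$-structures on $W$}\}
$$
is an equivalence.
\end{corollary}

Say that a continuous map $g : W \rightarrow \R^s$ is \emph{transverse} if $L = g^{-1}(0)$ is a manifold and has a neighborhood, identified with a neighborhood of $L \times 0$ in $L \times \R^s$, on which $g$ is the second projection. We regard the germ of this \emph{product neighborhood} as part of the data.

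\begin{theorem}[{\cite[Essay III, \S 1]{KS}, \cite{Quinn}, \cite[Ch.~9]{FQ}}] \label{thm:transverse}
Let $W$ be a topological manifold without boundary, of any dimension. Suppose $g : W \rightarrow \R^s$ is transverse near a closed subset $C$ whose complement has compact closure. Then $g$ has arbitrarily small transverse perturbations which agree with $g$, and have the given product neighborhood, near $C$.
\end{theorem}

\section{Slices and the Comparison Theorem}

Throughout this section $\theta$ is a vector bundle. There are two conditions to verify for $f$. The one concerning top-dimensional morphisms is smoothing theory.

\begin{proposition} \label{prop:top}
Let $n \neq 4$, and let $a, b$ be parallel $(n-1)$-morphisms of $\Bord_n^\theta$. Then $f$ induces an equivalence from the space of $n$-morphisms $a \rightarrow b$ to the space of $n$-morphisms $fa \rightarrow fb$.
\end{proposition}

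\begin{proof}
Both spaces map to the moduli space of topological $n$-manifolds $W$ which are standard at infinity. By Proposition \ref{prop:bord}, the induced map on homotopy fibers over $W$ is the map of Corollary \ref{cor:smoothing}, taken relative to infinity.
\end{proof}

For morphisms of lower dimension, we formalize the example in the introduction. We cannot hope to smooth $Y$ itself, so we look for smooth manifolds inside $Y \times \R^m$.

\begin{definition} \label{def:slice}
Let $Y$ be a $k$-morphism of $\TBord_n^\theta$ and set $m = n-k$. Suppose $p : Y \times \R^m \rightarrow \R^m$ is transverse, and that outside a compact subset of $Y \times \R^m$ it is the second projection, with its evident product neighborhood. We then call $X = p^{-1}(0)$ a \emph{slice} of $Y$.
\end{definition}

A slice $X$ agrees with $Y \times 0$ outside a compact set. Its product neighborhood identifies $\tau X \times \R^m$ with the restriction of $\tau(Y \times \R^m)$ to $X$, so it inherits a translation-invariant $\theta$-structure on $X \times \R^m$ which is standard at infinity. Thus $X$ is a $k$-morphism parallel to $Y$.

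The next lemma is the heart of the paper. It holds in every dimension.

\begin{lemma} \label{lem:slice}
Let $Y : a \rightarrow b$ be a $k$-morphism of $\TBord_n^\theta$, and let $X$ be a slice of $Y$. Then $X \cond Y$ in the $(\infty,n-k)$-category of morphisms from $a$ to $b$.
\end{lemma}

\begin{proof}
We use induction on $m = n-k$. If $m = 0$, then $X = Y$.

Suppose $m > 0$. Write $Y \times \R^m = (Y \times \R) \times \R^{m-1}$ and $p = (p_1, p')$, where
$$
p' : (Y \times \R) \times \R^{m-1} \rightarrow \R^{m-1}.
$$
Recall that $Y \times \R$ is the $(k+1)$-morphism $1_Y$. Let $C$ be the union of a closed neighborhood of $X$, lying in the interior of its product neighborhood, with the complement of a large relatively compact open set. Then $p'$ is transverse near $C$. The closure of the complement of $C$ is compact and disjoint from $X$, so $|p| \geq \delta$ there for some $\delta > 0$.

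By Theorem \ref{thm:transverse}, we may change $p'$ by less than $\delta$, keeping it fixed near $C$, so that it becomes transverse everywhere. This does not change the zero set of $p$. Now
$$
V := (p')^{-1}(0)
$$
is a slice of $1_Y$. By the inductive hypothesis, $V \cond 1_Y$.

It remains to factor $V$ through $X$. The function $p_1 : V \rightarrow \R$ is the coordinate of $Y \times \R$ outside a compact set. Its zero set is $X$, which is bicollared in $V$ by the product neighborhood. After a homotopy fixed on $X$ and at infinity, the $\theta$-structure of $V$ is translation-invariant on this collar, where it is that of $X$. Thus
$$
i := \{p_1 \leq 0\} : Y \rightarrow X, \qquad r := \{p_1 \geq 0\} : X \rightarrow Y
$$
are $(k+1)$-morphisms with $r \circ i \simeq V$. Hence $r \circ i \cond 1_Y$, as required.
\end{proof}

\begin{lemma} \label{lem:smoothslice}
Let $n \neq 4$ and $k < n$, and let $a, b$ be parallel $(k-1)$-morphisms of $\Bord_n^\theta$. Then every $k$-morphism $Y : fa \rightarrow fb$ has a slice equivalent to $f(X)$, for some smooth $X : a \rightarrow b$.
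\end{lemma}

\begin{proof}
Set $m = n-k$, and write $\ell$ for the $\theta$-structure on $Y \times \R^m$. Outside a compact set, $Y$ is a union of cylinders on smooth data. So there is a relatively compact open subset $U \subseteq Y$ such that $Y \times \R^m$ and $\ell$ are smooth near $C = (Y \setminus U) \times \R^m$. By Corollary \ref{cor:smoothing}, this smooth structure extends over the $n$-manifold $Y \times \R^m$, together with a smooth $\theta$-structure $\ell'$ whose underlying topological structure is homotopic to $\ell$ relative to $C$.

The projection $\pi : Y \times \R^m \rightarrow \R^m$ is a smooth submersion near $C$, though elsewhere it is merely continuous. By relative smooth approximation and Sard's theorem, we may choose $p : Y \times \R^m \rightarrow \R^m$ such that:
\begin{enumerate}
\item $p = \pi$ near $C$ and wherever $|\pi| \geq 2$;
\item $|p - \pi| < \frac{1}{2}$ everywhere;
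\item on the region $|\pi| < 1$, the map $p$ is smooth and has $0$ as a regular value.
\end{enumerate}
By (1), $p = \pi$ outside a compact set. By (2) and (3), $X = p^{-1}(0)$ is a smooth submanifold, and it has a smooth product neighborhood which is standard at infinity.

With the restriction of $\ell'$, the manifold $X$ is a $k$-morphism $a \rightarrow b$ of $\Bord_n^\theta$. With the restriction of $\ell$, it is a slice of $Y$. The homotopy from $\ell'$ to $\ell$ restricts to a path between $f(X)$ and this slice in the space of $k$-morphisms $fa \rightarrow fb$.
\end{proof}

We can now prove the main result.

\begin{theorem} \label{thm:main}
Let $n \neq 4$ and let $\theta$ be a vector bundle of rank $n$. Then $f : \Bord_n^\theta \rightarrow \TBord_n^\theta$ is a Karoubi equivalence. Consequently, for every Karoubi complete symmetric monoidal $(\infty,n)$-category $E$, restriction is an equivalence
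$$
\Map^\otimes(\TBord_n^\theta, E) \simeq \Map^\otimes(\Bord_n^\theta, E).
$$
\end{theorem}

\begin{proof}
The condition on $n$-morphisms is Proposition \ref{prop:top}. The condition on $k$-morphisms for $k < n$ follows from Lemmas \ref{lem:slice} and \ref{lem:smoothslice}. The last claim is Corollary \ref{cor:monoidal}.
\end{proof}

\section{Field Theories on Topological Manifolds}

We now draw out the consequences for field theories. In this section $E$ is a Karoubi complete symmetric monoidal $(\infty,n)$-category, and $E^{fd}$ is its space of fully dualizable objects. The first two corollaries need nothing beyond Theorem \ref{thm:main}.

\begin{corollary}
Let $n \neq 4$. If two vector bundles $\theta$ and $\theta'$ are isomorphic as microbundles, then $\Map^\otimes(\Bord_n^\theta,E) \simeq \Map^\otimes(\Bord_n^{\theta'},E)$.
\end{corollary}

\begin{proof}
The category $\TBord_n^\theta$ depends only on the microbundle underlying $\theta$.
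\end{proof}

Write $\Omega C$ for the endomorphism category of the unit of $C$. By definition, $\Omega$ preserves Karoubi equivalences, so the comparison descends to theories that are only partly extended.

\begin{corollary} \label{cor:loops}
Let $n \neq 4$ and $0 \leq k \leq n$, and let $\theta$ be a vector bundle. Then every symmetric monoidal functor from $\Omega^{n-k}\Bord_n^\theta$ to a Karoubi complete $(\infty,k)$-category extends over $\Omega^{n-k}\TBord_n^\theta$, uniquely up to a contractible choice.
\end{corollary}

For $k = 1$ this includes theories valued in vector spaces. For $k = 2$ it includes once-extended theories valued in Karoubi complete bicategories. These factor through homotopy bicategories, so they are of the kind that motivates \cite{Romo}.

\subsection{Framed Theories}

For the remaining results we invoke the smooth cobordism hypothesis. Its proof is outlined in \cite{Lurie}; see also \cite{GP}. For a point $s$ of the base $S$ of $\theta$, write $\theta_s$ for the fiber over $s$, so that a $\theta_s$-structure is a framing.

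\begin{theorem}[{\cite[Theorems 2.4.6 and 2.4.18]{Lurie}}] \label{thm:CH}
Evaluation at a point gives an equivalence $\Map^\otimes(\Bord_n^{fr},E) \simeq E^{fd}$. For a vector bundle $\theta$ over $S$, restriction gives an equivalence
$$
\Map^\otimes(\Bord_n^\theta,E) \simeq \lim_{s \in S} \Map^\otimes(\Bord_n^{\theta_s},E).
$$
\end{theorem}

\begin{theorem} \label{thm:topCH}
Let $n \neq 4$. Then evaluation at a point is an equivalence
$$
\Map^\otimes(\TBord_n^{fr},E) \simeq E^{fd}.
$$
The action of $O(n)$ on $E^{fd}$ extends to an action of $\Top(n)$, naturally in $E$.
\end{theorem}

\begin{proof}
The equivalence combines Theorems \ref{thm:main} and \ref{thm:CH}. The group $\Top(n)$ acts on $\TBord_n^{fr}$ by changing framings, and hence on $E^{fd}$. The action of $O(n)$ on $E^{fd}$ is defined in the same way from $\Bord_n^{fr}$, and $f$ is $O(n)$-equivariant.
\end{proof}

Although the theorem excludes dimension four, it says something about $4$-dimensional theories that have one more level of dualizability.

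\begin{corollary}
Let $x$ be a fully dualizable object of a Karoubi complete symmetric monoidal $(\infty,5)$-category. Then the framed $4$-dimensional theory defined by $x$ extends over $\TBord_4^{fr}$.
\end{corollary}

\begin{proof}
Restrict the topological $5$-dimensional theory of $x$ along the functor $\TBord_4^{fr} \rightarrow \TBord_5^{fr}$ given by product with $\R$.
\end{proof}

\subsection{Homotopy Fixed Points}

Now let $\theta : S \rightarrow B\Top(n)$ be any tangential structure. Define the space of \emph{homotopy fixed points} by
$$
(E^{fd})^{h\theta} := \lim_{s \in S} \Map^\otimes(\TBord_n^{\theta_s},E).
$$
By Theorem \ref{thm:topCH}, this is the space of sections of the bundle over $S$ with fiber $E^{fd}$ determined by the action of $\Top(n)$. If $S = BG$, it is the usual space of homotopy fixed points for $G$.

\begin{definition}
A topological bordism is \emph{smoothable} if the tangent microbundle of its $n$-manifold underlies a vector bundle. Write $\TBord_{n,sm}^\theta \subseteq \TBord_n^\theta$ for the subdiagram of smoothable bordisms. A \emph{field theory on smoothable $\theta$-manifolds} is a map $\TBord_{n,sm}^\theta \rightarrow E$ of diagrams on $\mathbf{Fin}_* \times (\Delta^{op})^n$.
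\end{definition}

For $n \neq 4$, smoothability means by Theorem \ref{thm:smoothing} that the $n$-manifold admits some smooth structure, with no regard for its cuts. It is a property of path components and is inherited by the pieces of a bordism, so we do have a subdiagram. This is not a Segal object, as smoothable pieces may glue to a non-smoothable whole. A field theory on it assigns values to all smoothable bordisms, compatibly with disjoint unions, with families of homeomorphisms and with every topological decomposition. No smooth structure is chosen.

\begin{theorem} \label{thm:fixed}
Let $n \neq 4$. For every tangential structure $\theta : S \rightarrow B\Top(n)$, restriction to framed manifolds is an equivalence
$$
\Map(\TBord_{n,sm}^\theta, E) \simeq (E^{fd})^{h\theta}.
$$
\end{theorem}

\begin{proof}
The restriction map is defined because framed bordisms are smoothable, and it is natural in $\theta$. Suppose first that $\theta$ underlies a vector bundle. Then every $\theta$-bordism is smoothable, and the claim follows from Theorem \ref{thm:CH} together with Theorem \ref{thm:main}, applied to $\theta$ and to each $\theta_s$.

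In general, let $S_0 := S \times_{B\Top(n)} BO(n)$. Let $S_\bullet$ be the \v{C}ech nerve of $S_0 \rightarrow S$, and let $\theta_q$ be the pullback of $\theta$ to $S_q$. Each $\theta_q$ underlies a vector bundle. The map $S_0 \rightarrow S$ is surjective on path components, so $|S_\bullet| \simeq S$ and
$$
(E^{fd})^{h\theta} \simeq \lim_{[q] \in \Delta} (E^{fd})^{h\theta_q}.
$$

Now fix a shape and a set of labels. The space of $\theta$-bordisms maps to the space of bordisms with no tangential structure, and its homotopy fiber over $M$ is the space of lifts of $M \rightarrow B\Top(n)$ to $S$. These spaces of lifts preserve pullbacks in $S$. Hence, levelwise, $\TBord_n^{\theta_\bullet}$ is the \v{C}ech nerve of $\TBord_n^{\theta_0} \rightarrow \TBord_n^\theta$. The realization of a \v{C}ech nerve of spaces is the union of the components in the image. Here these are the $\theta$-bordisms whose tangent microbundle lifts to $BO(n)$, so
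$$
|\TBord_n^{\theta_\bullet}| \simeq \TBord_{n,sm}^\theta
$$
as diagrams of spaces. Mapping into $E$ and applying the first case to each $\theta_q$ gives
$$
\Map(\TBord_{n,sm}^\theta,E) \simeq \lim_{[q] \in \Delta} \Map^\otimes(\TBord_n^{\theta_q},E) \simeq \lim_{[q] \in \Delta} (E^{fd})^{h\theta_q} \simeq (E^{fd})^{h\theta}. \qedhere
$$
\end{proof}

This tells us when a field theory is topological in the literal sense. We state the oriented case, writing $S\Top(n)$ for the orientation-preserving subgroup.

\begin{corollary}
Let $n \neq 4$, and let $Z$ be a smooth oriented theory valued in $E$. Then $Z$ extends to smoothable oriented topological manifolds if and only if its homotopy fixed point for $SO(n)$ extends to one for $S\Top(n)$. In that case, $Z$ takes equivalent values on closed smooth $n$-manifolds related by an orientation-preserving homeomorphism.
\end{corollary}

\begin{proof}
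By Theorems \ref{thm:CH} and \ref{thm:fixed}, restriction of theories is identified with restriction of fixed points along $SO(n) \rightarrow S\Top(n)$. Two such manifolds lie in the same path component of the space of smoothable oriented bordisms with empty boundary.
\end{proof}

\section{Contractible $4$-Manifolds}

To see that our hypotheses are needed, we examine a single example. Let $P$ be the Poincar\'e homology sphere, oriented as the boundary of the $E_8$ plumbing. By Freedman's theorem \cite{Freedman}, $P$ bounds a compact contractible topological $4$-manifold $A_0$. Set
$$
A := A_0 \natural A_0, \qquad \Sigma := \partial A = P \# P.
$$
In contrast, $\Sigma$ bounds no smooth homology ball. Such a ball could be glued to two copies of the plumbing to give a closed smooth manifold with the definite form $E_8 \oplus E_8$, contradicting Donaldson's theorem \cite{Donaldson}.

\begin{lemma} \label{lem:framing}
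For every $n \geq 4$, there is a smooth framing of $\Sigma \times \R^{n-3}$ for which $A$ is a $4$-morphism $\emptyset \rightarrow f(\Sigma)$ of $\TBord_n^{fr}$.
\end{lemma}

\begin{proof}
Since $A$ is contractible, $A \times \R^{n-4}$ has a topological framing. Compare its restriction to the boundary with any smooth framing. This gives a map $\Sigma \rightarrow \Top(n)/O(n)$, which is null-homotopic exactly when the restriction can be deformed to a smooth framing. The space $\Top(n)/O(n)$ is $2$-connected with $\pi_3 \cong \Z/2$; see \cite[Essay V, \S 5]{KS} for $n \geq 5$ and \cite[\S 8.7]{FQ} for $n = 4$. So the only obstruction lies in $H^3(\Sigma; \Z/2) \cong \Z/2$. It is additive under boundary connected sum, and therefore vanishes for $A_0 \natural A_0$.
\end{proof}

We must exclude the possibility that $A$ becomes smooth after composing with invertible bordisms.

\begin{lemma} \label{lem:homology}
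If $V : a \rightarrow b$ is an invertible $k$-morphism of $\TBord_n^{fr}$, then the inclusions of $a$ and $b$ into $V$ are isomorphisms on integral homology.
\end{lemma}

\begin{proof}
We use downward induction on $k$. Let $V'$ be an inverse, and write $V \cup V'$ for the composite from $a$ to $a$. If $k = n$, then $V \cup V'$ is homeomorphic to $1_a$ relative to its ends. If $k < n$, it is joined to $1_a$ by an invertible $(k+1)$-morphism, to which the inductive hypothesis applies. In either case $a \rightarrow V \cup V'$ is a homology isomorphism, and likewise so is $b \rightarrow V' \cup V$. Now consider the inclusions
$$
a \rightarrow V \rightarrow V \cup V' \rightarrow V \cup V' \cup V.
$$
The composite of the first two is a homology isomorphism. By excision, so is the composite of the last two. Hence all three are. The argument for $b$ is symmetric.
\end{proof}

\begin{theorem} \label{thm:sharp}
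Consider the functor $f : \Bord_n^{fr} \rightarrow \TBord_n^{fr}$.
\begin{enumerate}
\item If $n \leq 3$, then $f$ is an equivalence.
\item If $n = 4$, then $f$ is not an equivalence, even after Karoubi completion.
\item If $n \geq 5$, then $f$ is not an equivalence, but becomes one after Karoubi completion.
\end{enumerate}
\end{theorem}

\begin{proof}
For $k \leq 3$, the map $O(k) \rightarrow \Top(k)$ is an equivalence, the case $k = 3$ being Hatcher's theorem \cite{Hatcher}. So if $n \leq 3$, each $k$-morphism has a contractible space of smooth structures by Theorem \ref{thm:smoothing}, and its spaces of smooth and topological framings agree. By Proposition \ref{prop:bord}, this proves (1).

Now let $n \geq 4$, and suppose that $A : \emptyset \rightarrow f(\Sigma)$ is equivalent to $f(N)$ for a smooth $N : \emptyset \rightarrow \Sigma$. If $n = 4$, then $N$ is homeomorphic to $A$. If $n \geq 5$, then $N$ has the homology of $A$ by Lemma \ref{lem:homology}. Either way $N$ is a smooth homology ball bounded by $\Sigma$, which is impossible. So $f$ is not an equivalence.

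For $n = 4$, this failure occurs in a space of top-dimensional morphisms. Such spaces are unchanged by the Karoubi equivalences $C \rightarrow \widehat{C}$, which proves (2). The rest of (3) is Theorem \ref{thm:main}.
\end{proof}

By the Yoneda lemma, for every $n \geq 4$ there is therefore a target for which restriction from topological to smooth framed theories is not an equivalence, and for $n = 4$ this target may be taken to be Karoubi complete. Neither hypothesis of Theorems \ref{thm:main} and \ref{thm:topCH} can be removed.

For $n = 5$, the example shows concretely what completion supplies. Any smooth slice $X$ of $A$ is a $4$-manifold with boundary $\Sigma$, and by Donaldson's theorem it has homology that $A$ lacks. The $5$-dimensional bordism $i \circ r : X \rightarrow X$ is smoothable and idempotent. It does not split in $\Bord_5^{fr}$, since a splitting would be equivalent to $A$ in $\TBord_5^{fr}$. Freedman's manifold is the missing splitting.

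\end{document}
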